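\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[$e$-computability and the failure of Strassen's conjecture]{Symmetric tensors: $e$-computability and the exact failure of Strassen's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Strassen's Conjecture for every sum of $e$-computable forms, where $e$ may vary with the summand. We then drop all hypotheses and determine, for any form $F$ of degree $d\geq 3$, the least amount by which adding $F$ can raise the Waring rank of a form in other variables. It follows that Strassen's Conjecture fails in every degree $d\geq 3$, even when one of two summands is $x^{d-1}y$, and that Comon's Conjecture fails in every order $d\geq3$ by an arbitrarily large amount.
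\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. Every form $F$ of degree $d$ over $k$ admits {\it Waring decompositions}, that is, expressions
\[
F=L_1^d+\cdots+L_r^d
\]
in which the $L_i$ are linear forms. The length of a shortest one is the {\it (Waring) rank} $\rk(F)$. The symmetric version of Strassen's Conjecture (see \cite{St,CCC}) predicts that
\[
\rk(F_1+\cdots+F_r)=\rk(F_1)+\cdots+\rk(F_r)
\]
for forms $F_i$ of the same degree $d\geq 2$ in disjoint sets of variables.

This was proved for monomials in \cite{CCG}. It was proved in \cite{CCC} for two binary forms, and for a power of a linear form together with an arbitrary form. Carlini, Catalisano, Chiantini, Geramita and Woo \cite{CCCGW} introduced $e$-computable forms, a class which includes all monomials and all binary forms. Their main result, \cite[Theorem 5.5]{CCCGW}, gives additivity when the $F_i$ are $e$-computable for one and the same $e$ and satisfy $(F_i^\perp)_e=0$. Further sufficient conditions are in \cite{Te,CCO}. Recently Li \cite{Li1} proved additivity for a Hankel tensor, such as a binary form, together with any form whose tensor rank equals its Waring rank, and in \cite{Li2} he bounded the failure of additivity for cubics. In the other direction, Shitov disproved Strassen's original conjecture on tensors \cite{Sh1}, and his preprint \cite{Sh2} reports counterexamples to the symmetric version for cubics. We know of no earlier counterexample of higher degree, or with a binary or monomial summand.

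Our first result, Theorem \ref{mixed}, removes both restrictions from the theorem of \cite{CCCGW}: the rank is additive as soon as each $F_i$ is $e_i$-computable for some $e_i$. One would then like to leave one of the summands completely arbitrary. Our main result, Theorem \ref{main}, says exactly what happens in that case. Let $F$ be any form of degree $d\geq3$, and let $V$ be the span of its essential variables. Then
\begin{equation}\label{formula}
\min_G\ \bigl(\rk(F+G)-\rk(G)\bigr)\;=\;\max_\pi\ \bigl(2\dim\pi(V)-\rk(\pi F)\bigr),
\end{equation}
where $G$ runs over the forms of degree $d$ in new variables and $\pi$ runs over the linear substitutions of the variables of $F$.

Formula \eqref{formula} characterizes the forms which satisfy Strassen's Conjecture with every partner. In degree at least three, the only such binary forms are those of rank at most two, and the only such monomials are $x^d$ and $xyz$. The forms $G$ which attain the minimum also violate Comon's Conjecture, which asserts that Waring rank and tensor rank agree. Over $\mathbb C$, counterexamples to this conjecture have been given in orders three and four (see \cite{Lo} and the work of Shitov described there). In \cite{Li3} Li obtained gaps two and three in order three, and asked whether the gap can be unbounded. We show that it is unbounded in every order $d\geq3$. Our forms $G$ are not explicit, and we do not estimate how many variables they need.

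Section \ref{basic} fixes notation. Section \ref{ecomp} treats sums of $e$-computable forms, and Section \ref{lower} proves the inequality $\geq$ in \eqref{formula}. Section \ref{stab} contains our main tool, a stability theorem for long Waring decompositions which are close to generic. We use it in Section \ref{arbitrary} to complete the proof of \eqref{formula}. The applications are collected in Section \ref{examples}.

%%%%%%%%%%%%%%%%%%%%
\section{Basic facts}\label{basic}

We view a form of degree $d$ as an element of $S^dV$, where $V$ is a finite dimensional space of linear forms, and we put $\rk(0)=0$. A linear map $\pi:V\to V'$ sends $F$ to a form $\pi F\in S^dV'$ with $\rk(\pi F)\leq\rk(F)$. In particular the rank does not depend on the ambient space. We say that $F\in S^dV$ is {\it concise} if it does not lie in $S^dV'$ for a proper subspace $V'\subset V$. In that case $\dim V$ is the number of {\it essential variables} of $F$. Scalar coefficients, such as signs, will be absorbed into $d$-th powers without comment.

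The ring $T=\operatorname{Sym}(V^*)$ acts on $\operatorname{Sym}(V)$ by differentiation. We write $g\circ F$ for this action and $F^\perp\subset T$ for the annihilator of $F$. The following is classical, see \cite{IK}.

\begin{lem}[Apolarity Lemma]
Let $\X=\{[L_1],\ldots,[L_r]\}\subset\PP(V)$. A form $F\in S^dV$ is a linear combination of the $L_i^d$ if and only if $I_\X\subset F^\perp$.
\end{lem}

\begin{defn}[{\cite[Definition 3.5]{CCCGW}}]
For an ideal $I\subset T$ generated in degree $e>0$ and a general $t\in I_e$, put
\[
b(F,I)=\dim_k T/\bigl((F^\perp:I)+(t)\bigr).
\]
The form $F$ is {\it $e$-computable} if $\rk(F)=b(F,I)/e$ for some such $I$.
\end{defn}

\begin{rem}\label{transfer}
Let $\Omega\supset k$ be an algebraically closed field. For a fixed degree and number of variables, having a given Waring rank, or a given tensor rank, is a first order condition on the coefficients of a form. By elimination of quantifiers, a first order statement with parameters in $k$ holds over $k$ if and only if it holds over $\Omega$. So, to prove that forms with prescribed ranks exist, we may work over $\Omega$.
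\end{rem}

%%%%%%%%%%%%%%%%%%%%
\section{Sums of $e$-computable forms}\label{ecomp}

In this section $F_i\in S^dV_i$ for $i=1,\ldots,r$ and $F=F_1+\cdots+F_r$. We write $T^{[i]}=\operatorname{Sym}(V_i^*)$, and $T$ for the polynomial ring generated by all the $T^{[i]}$. We follow the strategy of \cite[Section 5]{CCCGW}, except that we cut with a polynomial which need not be homogeneous.

\begin{prop}\label{sumbound}
Let $I_i\subset T^{[i]}$ be an ideal generated in degree $e_i$, where $0<e_i<d$. Then
\[
\rk(F)\geq\sum_{i=1}^r\frac{b(F_i,I_i)}{e_i}.
\]
\end{prop}

\begin{proof}
Write $b_i=b(F_i,I_i)$. Setting variables equal to zero does not increase the rank, so we may assume that all $b_i>0$, that is, $I_i\not\subset F_i^\perp$. We may also assume $e_1\leq\cdots\leq e_r$. Let $\X$ be a set of $\rk(F)$ points with $I_\X\subset F^\perp$. Let $n_i$ be the number of points of $\X$ at which $I_1,\ldots,I_{i-1}$ vanish and $I_i$ does not. Choose general forms $t_i\in(I_i)_{e_i}$.

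{\em Claim: for $1\leq q\leq r$ we have $\sum_{i\leq q}e_in_i\geq\sum_{i\leq q}b_i$.}

Let $I=(I_1,\ldots,I_q)\subset T$ and $t=t_1+\cdots+t_q$. Then $I_\X:I$ is the ideal of the set $\X'$ of points counted by $n_1,\ldots,n_q$. Let $R$ be the local ring at the origin of the affine cone over $\X'$. It has finite colength in the product $\widetilde R$ of the local rings of the lines of this cone. On a line counted by $n_i$, the polynomial $t$ vanishes at the origin to order exactly $e_i$, because $t_1,\ldots,t_q$ are general. Hence
\begin{equation}\label{length}
\dim R/tR=\dim\widetilde R/t\widetilde R=\sum_{i\leq q}e_in_i.
\end{equation}

For $i\leq q$ let $J_i=(F_i^\perp:I_i)+(t_i)$, computed in $T$. This ideal has colength $b_i$ and contains $V_j^*$ for all $j\neq i$. It also contains $I_\X:I$, since $F^\perp:I_i=F_i^\perp:I_i$. Thus $R/(t_1,\ldots,t_q)$ maps onto $T/(J_1\cap\cdots\cap J_q)$, whose part of positive degree is the direct sum of those of the $T/J_i$. So
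\begin{equation}\label{fibre}
\dim R/(t_1,\ldots,t_q)\geq\sum_{i\leq q}b_i-(q-1).
\end{equation}

By \eqref{length} and \eqref{fibre}, it is enough to show that $t_2,\ldots,t_q$ are linearly independent in $R/tR$. Suppose that $\sum_{i\leq q} c_it_i\in tR$, with $c_i\in k$ and $c_1=0$. Then there are $u,v\in T$ with $u(0)\neq0$ such that $\sum(c_iu-v)t_i\in I_{\X'}$. This polynomial lies in $I$, so it also vanishes on the cone over $\X\setminus\X'$. It therefore lies in $I_\X\subset F^\perp$, which gives
\[
\sum_{i\leq q}(c_iu-v)t_i\circ F_i=0.
\]
The summands involve disjoint sets of variables, so each is a constant. The component of degree $d-e_i>0$ of the $i$-th summand is $(c_iu(0)-v(0))\,t_i\circ F_i$, and $t_i\circ F_i\neq0$. Hence $c_iu(0)=v(0)$ for all $i$, and so $c_i=c_1=0$. This proves the Claim.

Now multiply the $q$-th inequality by $1/e_q-1/e_{q+1}\geq0$, where $1/e_{r+1}=0$, and add. We get $|\X|\geq\sum n_i\geq\sum b_i/e_i$.
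\end{proof}

\begin{thm}\label{mixed}
Let $F_1,\ldots,F_r$ be forms of degree $d\geq2$ in disjoint sets of variables. If each $F_i$ is $e_i$-computable for some $e_i$, then
\[
\rk(F_1+\cdots+F_r)=\rk(F_1)+\cdots+\rk(F_r).
\]
\end{thm}

\begin{proof}
We may assume that the $F_i$ are nonzero. Let $I_i$ compute the rank of $F_i$. If $e_i\geq d$, then $F_i^\perp:I_i$ contains all the variables, so $\rk(F_i)\leq1/e_i<1$, which is absurd. Thus Proposition \ref{sumbound} applies and gives the inequality $\geq$. The other inequality is clear.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Lower bound for the rank of a sum}\label{lower}

The following lemma removes two powers with each substitution. Substitutions of this kind underlie \cite[Proposition 3.1]{CCC}.

\begin{lem}\label{twoforone}
Let $d\geq2$, let $V'\subset V''$, and let $H=z_1^d+\cdots+z_R^d$ with $z_i\in V''$. Suppose that $H\in S^dV'$ and that the classes of the $z_i$ span a subspace of dimension $q$ in $V''/V'$. Then $\rk(H)\leq R-2q$.
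\end{lem}

\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. Let $q>0$. We may assume $V''=V'+\langle z_1,\ldots,z_R\rangle$. Since $\sum z_i^d$ vanishes modulo $V'$, at least two of the $z_i$, say $z_1$ and $z_2$, are not in $V'$. Put $V_0=V'+\langle z_3,\ldots,z_R\rangle$.

Consider the vectors $u=z_1-\zeta z_2$ with $\zeta^d=-1$. If $V_0=V''$, choose $\zeta$ so that $u\notin V'$. If $V_0\neq V''$, then $z_1^d+z_2^d=0$ modulo $V_0$, so $V_0$ is a hyperplane, and we choose $\zeta$ so that $u\notin V_0$. In each case at most one value of $\zeta$ is excluded. Now $V'$ embeds in $V''/\langle u\rangle$, and $V_0$ maps onto this quotient. There we have $H=z_3^d+\cdots+z_R^d$, so by induction $\rk(H)\leq R-2-2(q-1)$.
\end{proof}

\begin{defn}
For a concise form $F\in S^dV$ we put
\[
\mu(F)=\max_\pi\ \bigl(2\dim\pi(V)-\rk(\pi F)\bigr),
\]
where $\pi$ runs over the projections of $V$ onto its quotient spaces.
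\end{defn}

By Remark \ref{transfer}, $\mu(F)$ does not change if we replace $k$ by a larger algebraically closed field.

\begin{prop}\label{mulower}
Let $d\geq2$ and let $F\in S^dV$ be concise. For every $G\in S^dW$, the form $F+G\in S^d(V\oplus W)$ satisfies
\[
\rk(F+G)\geq\rk(G)+\mu(F).
\]
\end{prop}

\begin{proof}
Let $F+G=\sum(v_j+w_j)^d$ be a minimal decomposition, with $v_j\in V$ and $w_j\in W$. Then $F=\sum v_j^d$, so the $v_j$ span $V$. For any $\pi$ we have
\[
G=\sum(\pi v_j+w_j)^d-\pi F.
\]
Insert a minimal decomposition of $\pi F$ and apply Lemma \ref{twoforone} with $V'=W$. This gives $\rk(G)\leq\rk(F+G)+\rk(\pi F)-2\dim\pi(V)$.
\end{proof}

For cubics, the bound obtained by taking $\pi$ to be the identity is contained in \cite{Li2}.

%%%%%%%%%%%%%%%%%%%%
\section{Decompositions which are almost generic}\label{stab}

From now on $d\geq3$ is fixed. In this section and the next we work over an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. We let $W=\Omega^n$, with basis $x_1,\ldots,x_n$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$. They may depend on $d$, and in Section \ref{arbitrary} on $F$, and they are uniform in the remaining data. A product of subspaces means the span of the products of their elements.

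We measure genericity by transcendence degree, as Shitov does in \cite{Sh1}.

\begin{defn}
Let $k\subset K\subset\Omega$ be a field. The {\it defect} over $K$ of a finite family $w=(w_j)_{j\in J}$ of vectors of $\Omega^n$ is
\[
\df_K(w)=n|J|-\trdeg_KK(w),
\]
where $K(w)$ is generated by all the coordinates. The family is {\it generic} if $\df_k(w)=0$.
\end{defn}

\begin{rem}\label{defect}
We will use the following standard facts freely.

a) The defect does not increase if we pass to a subfamily, shrink $K$, or apply a linear surjection $\Omega^n\to\Omega^{n'}$ defined over $K$.

b) Adjoining $s$ elements to $K$ increases the defect by at most $s$.

c) A subspace $L\subset W$ of dimension $l$ is the kernel of a surjection $W\to\Omega^{n-l}$ which is defined over a field generated over $k$ by at most $ln$ elements. We always identify $W/L$ with $\Omega^{n-l}$ by such a map.

d) Let the $K$-derivations $\delta:\Omega\to\Omega$ act on coordinates. Since the characteristic is zero, the families $(\delta w_j)_{j\in J}$ form a subspace of $W^J$ of codimension $\df_K(w)$.
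\end{rem}

\begin{lem}\label{growth}
Let $b\geq1$.

(i) For a subspace $P\subset\Omega^s\otimes S^{b-1}W$ we have $\dim WP\geq(n/b)\dim P$.

(ii) For a subspace $P\subset S^{b-1}W$ we have $\dim WP\geq\sum_{p=1}^n\dim P^{(p)}$, where $P^{(p)}$ is obtained from $P$ by setting $x_{p+1}=\cdots=x_n=0$.
\end{lem}

\begin{proof}
(i) Fix a monomial order. The product of a variable and an initial monomial of $P$ is an initial monomial of $WP$, and a monomial of degree $b$ is such a product in at most $b$ ways.

(ii) The kernel of the surjection $(WP)^{(p)}\to(WP)^{(p-1)}$ contains $x_pP^{(p)}$.
\end{proof}

\begin{lem}\label{spans}
Let $w=(w_j)_{j\in J}$ be a family in $W$ with $\df_K(w)\leq D$. Let $a_j\in K^s$ for $j\in J$, let $b\geq1$ and let $0<t<n$.

(i) If $\sum a_j\otimes w_j^b$ has coefficients in $K$, then $\dim\langle a_j\otimes w_j^{b-1}:j\in J\rangle\leq bD/n$.

(ii) Let $h=\dim\langle a_j\otimes w_j^b:j\in J\rangle$. There is a subset $J'\subset J$ such that
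\[
|J\setminus J'|\leq h+\frac D{n-t},\qquad\dim\langle a_j:j\in J'\rangle\leq\frac{b!\,h}{t^b}.
\]

(iii) $\dim\langle w_j^b:j\in J\rangle\geq\min\{t^b/b!,\ |J|-D/(n-t)\}$.
\end{lem}

\begin{proof}
(i) The linear map $(u_j)\mapsto\sum a_j\otimes w_j^{b-1}u_j$ on $W^J$ kills $(\delta w_j)$ for every $K$-derivation $\delta$. So its image $W\langle a_j\otimes w_j^{b-1}\rangle$ has dimension at most $D$. Now use Lemma \ref{growth}(i).

(ii) Order $J$, and put $K_j=K(w_i:i<j)$ and $H_j=\langle a_i\otimes w_i^b:i<j\rangle$. Let $J'$ consist of the $j$ for which $\trdeg_{K_j}K_j(w_j)\geq t$ and $a_j\otimes w_j^b\in H_j$. The first condition fails at most $D/(n-t)$ times, and the second fails $h$ times.

For $j\in J'$, the space $P_j=\{f\in S^bW:a_j\otimes f\in H_j\}$ is defined over $K_j$ and contains $w_j^b$. Hence the coefficients of $w_j^b$ span a $K_j$-vector space of dimension at most $\dim P_j$. At least $t$ coordinates of $w_j$ are algebraically independent over $K_j$, so $\dim P_j\geq t^b/b!$. For linearly independent vectors $a_j$ the sum of the spaces $a_j\otimes P_j$ is direct, and it has dimension at most $h$. This gives the second inequality.

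(iii) Apply (ii) with $s=1$ and all $a_j=1$. If $h<t^b/b!$, then $J'$ is empty.
\end{proof}

The next lemma will match the terms of two decompositions. Let $X$ and $Y$ be disjoint sets with $M$ elements each, where $M\to\infty$, and give $\Omega^{X\cup Y}$ the componentwise product. We call a subspace {\it balanced} if it and its projections to $\Omega^X$ and $\Omega^Y$ all have dimension $(1+o(1))M$. The kernels of the two projections then have dimension $o(M)$. So a subspace of codimension $o(M)$ in a balanced space is balanced.

The proof combines Petridis' argument for Pl\"unnecke's inequality \cite{Pe} with the transform used to prove linear versions of Kneser's theorem \cite{HLX}. For these methods in algebras see \cite{BL,MZ}, and for another use of Kneser's theorem in the study of ranks see \cite{Li1}.

\begin{lem}\label{pairing}
Fix $b\geq1$. Let $A,E',U\subset\Omega^{X\cup Y}$ be subspaces with $AE'\subset U$. Assume that $E'$ and $U$ are balanced, and that the projection of $A^b$ to $\Omega^X$ has dimension $M-o(M)$. Then there are a balanced subspace $C\subset E'$, a set $J\subset X$ with $|J|=M-o(M)$, an injection $j\mapsto j'$ of $J$ into $Y$, and scalars $\nu_j\neq0$, such that
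\[
f_{j'}=\nu_jf_j\qquad\text{for all }f\in AC\text{ and }j\in J.
\]
\end{lem}

\begin{proof}
A general element of $A$ vanishes at only $o(M)$ points of $X$. Multiplication by it on $E'$ therefore has a kernel of dimension $o(M)$. So there is a positive $\varepsilon=o(1)$ such that
\[
\dim U\leq\dim E'+\varepsilon^2M,\qquad\dim AC\geq\dim C-\varepsilon^2M\quad\text{for all }C\subset E'.
\]
Choose $C\subset E'$ to minimize $\dim AC-(1+\varepsilon)\dim C$. Comparing with $E'$ we find
\[
-\varepsilon^2M-\varepsilon\dim C\leq\varepsilon^2M-\varepsilon\dim E',
\]
so $\dim C\geq\dim E'-2\varepsilon M$. Thus $C$ and $D=AC$ are balanced.

{\em Claim: $\dim BAC\leq(1+\varepsilon)\dim BC$ for every subspace $B$.}

We use induction on $\dim B$. Write $B=B'+\langle g\rangle$ and $C'=\{c\in C:gc\in B'C\}$. Since $gAC'\subset B'AC$, the minimality of $C$ gives
\[
\dim BAC/B'AC\leq\dim AC/AC'\leq(1+\varepsilon)\dim C/C'=(1+\varepsilon)\dim BC/B'C,
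\]
and the Claim follows.

In particular $\dim A^bD\leq(1+\varepsilon)^{b+1}\dim C=M+o(M)$. Delete the $o(M)$ coordinates on which $D$ vanishes identically. Now $D$ and $A^b$ both contain invertible elements. Put $B=g^{-1}A^b$, where $g\in A^b$ is invertible. Then
\[
1\in B,\qquad\dim B\geq M-o(M),\qquad\dim BD\leq M+o(M).
\]

Start from $(B_0,D_0)=(B,D)$. Suppose that $B_iD_i\not\subset D_i$. Since $D_i$ is spanned by its invertible elements, there is an invertible $f\in D_i$ with $fB_i\not\subset D_i$. Put
\[
B_{i+1}=B_i\cap f^{-1}D_i,\qquad D_{i+1}=D_i+fB_i.
\]
Then $1\in B_{i+1}\subsetneq B_i$ and $B_{i+1}D_{i+1}\subset B_iD_i$, and the sum of the two dimensions is unchanged. The process ends with a pair $(B_*,D_*)$ such that
\[
D\subset D_*=B_*D_*\subset BD,\qquad\dim B_*\geq M-o(M).
\]

The algebra generated by $B_*$ consists of the functions which are constant on the blocks of some partition of the coordinates, and there are at least $\dim B_*$ blocks. Being a module over this algebra, $D_*$ is the direct sum of its restrictions to the blocks. Let $d_\beta\geq1$ be the dimension of the restriction of $D$ to the block $\beta$. Then $\sum d_\beta\leq M+o(M)$. Hence there are $(1+o(1))M$ blocks, and
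\[
\sum_{d_\beta\geq2}d_\beta\leq2\sum_\beta(d_\beta-1)=o(M).
\]
Since $D$ is balanced, $M-o(M)$ of the blocks with $d_\beta=1$ meet $X$, and likewise for $Y$. So $M-o(M)$ of them meet both. Choose $j\in X$ and $j'\in Y$ in each of these blocks.
\end{proof}

\begin{prop}\label{onestep}
Assume that
\[
\sqrt n\leq M\leq2n^{d-3/2},\qquad n^{1-1/(2d)}\leq\lambda\leq n/\log^3n.
\]
Let $w_j,y_j\in W$, for $1\leq j\leq M$, satisfy
\[
\sum w_j^d=\sum y_j^d,\qquad\df_k(w)\leq\lambda M.
\]
For $n$ large there is a subspace $L\subset W$ with $\dim L\leq2\lambda\log^2n$ such that, after renumbering the $y_j$, we have $w_j^d=y_j^d$ in $S^d(W/L)$ for all but $o(M)$ indices $j$.
\end{prop}

\begin{proof}
Put $H_w=\langle w_j^{d-1}\rangle$, $H_y=\langle y_j^{d-1}\rangle$ and $H=H_w+H_y$. There are five steps.

\smallskip
Step 1: {\it After setting $\lceil\lambda\log^2n\rceil$ variables equal to zero, the spaces $H_w$, $H_y$ and $H$ have dimension $(1+o(1))M$.}

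For $n$ large we have $\lambda^{d-1}/(d-1)!>M$. For $p\geq2\lambda$, apply Lemma \ref{spans}(iii) with $t=\lambda$ to the projections of the $w_j$ to the first $p$ coordinates. We obtain
\begin{equation}\label{hw}
\dim H_w^{(p)}\geq M(1-2\lambda/p),
\end{equation}
and this is trivially true for $1\leq p<2\lambda$. For each $k$-derivation $\delta$ we have $\sum w_j^{d-1}\delta w_j=\sum y_j^{d-1}\delta y_j\in WH_y$. By Remark \ref{defect}(d), $WH_y$ has codimension at most $\lambda M$ in $WH$. Together with Lemma \ref{growth}(ii) and \eqref{hw}, this gives
\begin{equation}\label{wh}
nM-O(\lambda M\log n)\leq\dim WH\leq n\dim H_y+\lambda M\leq nM+\lambda M.
\end{equation}
Let $n'=\lceil\lambda\log^2n\rceil=o(n)$ and $p=n-n'$. The last $n'$ terms of the sum in Lemma \ref{growth}(ii) are each at least $\dim H^{(p)}$, so
\[
n'\dim H^{(p)}+pM-O(\lambda M\log n)\leq nM+\lambda M.
\]
Hence $\dim H^{(p)}\leq M+O(M/\log n)$.

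We now set $x_{p+1}=\cdots=x_n=0$ and write $n$ for $p$. The defect does not increase, so \eqref{hw} and \eqref{wh} hold for the new data. They show that $H_w$ and $H_y$ have dimension $M-o(M)$, and Step 1 is proved. It remains to find, for the new data, a suitable subspace $L$ of dimension at most $\sqrt n$.

\smallskip
Fix $\zeta$ with $\zeta^d=-1$. List the $w_j$ as $(z_i)_{i\in X}$ and the $\zeta y_j$ as $(z_i)_{i\in Y}$, so that $\sum z_i^d=0$. Consider the following subspaces of $\Omega^{X\cup Y}$:
\[
U=\{(\Theta(z_i))_i:\Theta\in S^{d-1}W^*\},\qquad
E=U^\perp=\Bigl\{\alpha:\sum\alpha_iz_i^{d-1}=0\Bigr\}.
\]
By Step 1 both are balanced. For $\alpha,\beta\in E$ put
\[
Q(\alpha,\beta)=\sum\alpha_i\beta_iz_i^{d-2}\in S^{d-2}W.
\]

Step 2: {\it There are a balanced subspace $E'\subset E$ and a subspace $P\subset S^{d-2}W$ of dimension $O(M/n)$ such that $Q(E,E')\subset P$.}

Let $\mathcal K\subset W\otimes\Omega^{X\cup Y}$ be the kernel of $(u_i)\mapsto\sum u_iz_i^{d-1}$. By \eqref{wh} we have $\dim\mathcal K\leq nM+O(\lambda M\log n)$. It contains $W\otimes E$. It also contains the space $\mathcal D$ of the families $(\delta z_i)$, where $\delta$ is a $k$-derivation, and $\dim\mathcal D\geq nM-\lambda M$. So $\mathcal D\cap(W\otimes E)$ has codimension $O(\lambda M\log n)$ in $W\otimes E$. Moreover, applying $\delta$ to the relation given by $\alpha\in E$ we see that
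\begin{equation}\label{deriv}
\sum\alpha_iz_i^{d-2}\delta z_i\in H.
\end{equation}

Let $s=\lceil\lambda\log n\rceil$. For any $\alpha^1,\ldots,\alpha^s\in E$, define
\[
\Psi:E\to\Omega^s\otimes S^{d-2}W,\qquad\Psi(\beta)=\bigl(Q(\alpha^l,\beta)\bigr)_{l=1}^s.
\]
The map $x\otimes\beta\mapsto x\Psi(\beta)$ sends $W\otimes E$ onto $W\Psi(E)$. By \eqref{deriv} it sends $\mathcal D\cap(W\otimes E)$ into $\Omega^s\otimes H$. Therefore $\dim W\Psi(E)=O(sM)$, and Lemma \ref{growth}(i) gives
\[
\dim\Psi(E)=O(sM/n)=o(M).
\]

We now choose the $\alpha^l$ one at a time. Put $E_0=E$. Let $\alpha^l\in E$ be such that $Q(\alpha^l,\cdot)$ has the largest possible rank on $E_{l-1}$, and let $E_l\subset E_{l-1}$ be its kernel. These $s$ ranks add up to $\dim\Psi(E)$, so one of them, say the $l$-th, is $O(M/n)$. Take $E'=E_l$ and $P=Q(\alpha^l,E_{l-1})$. Then $E'$ has codimension $o(M)$ in $E$. If we had $Q(\alpha,\beta)\notin P$ for some $\alpha\in E$ and $\beta\in E'$, then $Q(\alpha^l+\tau\alpha,\cdot)$ would have larger rank on $E_{l-1}$ for general $\tau$ (this is the argument of Flanders \cite{Fl}). This proves Step 2.

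\smallskip
Let $P^\perp\subset S^{d-2}W^*$ be the annihilator of $P$, and let $A=\{(\theta(z_i))_i:\theta\in P^\perp\}$. Step 2 says that $AE'\subset E^\perp=U$.

\smallskip
Step 3: {\it The projection of $A^{d-1}$ to $\Omega^X$ has dimension $M-o(M)$.}

Take the reduced echelon basis of $P^\perp$ for a monomial order. All but $\dim P=o(n^{d-2})$ of the monomials of degree $d-2$ are initial monomials of basis elements. Each basis element has at most $\dim P$ further nonzero coefficients. Any $n/2$ variables support an initial monomial, so we can successively choose $q=\lfloor n/(2d)\rfloor$ basis elements $\theta_1,\ldots,\theta_q$ with pairwise coprime initial monomials.

The fibres of $\theta=(\theta_1,\ldots,\theta_q):\Omega^n\to\Omega^q$ have dimension at most $n-q$, as one sees from their initial ideals. This map is defined over a field $K$ generated by $q\dim P=O(M)$ elements. Hence the family of the vectors $\theta(w_j)\in\Omega^q$ has defect at most $\df_K(w)=o(nM)$ over $K$. By Lemma \ref{spans}(iii) with $t=q/2$, the $(d-1)$-th powers of these vectors span a space of dimension $M-o(M)$. This is also the dimension of the space of functions on $X$ given by forms of degree $d-1$ in $\theta_1,\ldots,\theta_q$, and Step 3 follows.

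\smallskip
We can now apply Lemma \ref{pairing}. Let $C$, $J$, $j'$ and $\nu_j$ be as in that lemma, and put $u_j=z_j+\nu_jz_{j'}$ for $j\in J$. Renumber the $y_j$ so that $z_j=w_j$ and $z_{j'}=\zeta y_j$.

\smallskip
Step 4: {\it After removing $o(M)$ indices from $J$, the $u_j$ span a subspace $L$ of dimension $o(M/n^{d-2})$.}

Let $C_0\subset C$ consist of the vectors which vanish outside the pairs $\{j,j'\}$. It is balanced, so its projection to $\Omega^J$ has dimension $M-o(M)$. For $c\in C_0$ and $\theta\in P^\perp$, the vector $(c_i\theta(z_i))_i$ lies in $AC\subset U$, so it equals $(\Theta(z_i))_i$ for some $\Theta\in S^{d-1}W^*$. Letting $\Theta$ act on $\sum z_i^d=0$ we get
\[
0=\sum_ic_i\theta(z_i)z_i=\sum_{j\in J}c_j\theta(w_j)u_j.
\]
Thus the tensors $u_j\otimes w_j^{d-2}$ span a space of dimension $o(M)$ modulo $W\otimes P$.

Let $r=\lceil\sqrt n\rceil$. Choose a linear map $\psi:W\to\Omega^r$ which is injective on the span of any $r$ of the $u_j$, and put $a_j=\psi(u_j)$. Then
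\[
\dim\langle a_j\otimes w_j^{d-2}:j\in J\rangle\leq o(M)+r\dim P=o(M).
\]
Over the field generated by the $a_j$, the defect of $w$ is at most $(\lambda+r)M=o(nM)$. Apply Lemma \ref{spans}(ii) with $t=n/2$. After removing $o(M)$ indices, the $a_j$ span a space of dimension $o(M/n^{d-2})$, which is less than $\sqrt n$. By the choice of $\psi$, the corresponding $u_j$ span a space of the same dimension.

\smallskip
Step 5: {\it Conclusion.}

Denote classes modulo $L$ by a bar. For $j\in J$ we have $\bar u_j=0$, so $\bar y_j^d=\gamma_j\bar w_j^d$ for some scalar $\gamma_j$. Hence
\[
\sum_{j\in J}(1-\gamma_j)\bar w_j^d=\sum_{j\notin J}(\bar y_j^d-\bar w_j^d).
\]
Let $K$ be generated by the $\gamma_j$, the entries of the map $W\to W/L$, and the coordinates of the $o(M)$ vectors on the right. These are $o(nM)$ elements, so $(\bar w_j)_{j\in J}$ has defect $o(nM)$ over $K$. By Lemma \ref{spans}(i), the $\bar w_j^{d-1}$ with $j\in J$ and $\gamma_j\neq1$ span a space of dimension $o(M)$. By Lemma \ref{spans}(iii) with $t=n/2$, there are only $o(M)$ such indices, and we are done.
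\end{proof}

By iterating the proposition we can dispose of the exceptional indices.

\begin{thm}\label{stability}
Let $n\leq N\leq n^{d-3/2}$. Let $w=(w_1,\ldots,w_N)$ be a family in $W$ such that $\df_k(w)\leq n^{1-1/(2d)}N$ and every subfamily of at most $N/2$ vectors is generic. Suppose that
\[
w_1^d+\cdots+w_N^d=y_1^d+\cdots+y_N^d,
\]
where some of the $y_j\in W$ may be zero. Then there is a subspace $L\subset W$ of dimension $O(n/\log n)$ such that, after renumbering the $y_j$ and multiplying them by $d$-th roots of unity, $y_j-w_j\in L$ for all $j$.
\end{thm}

\begin{proof}
We construct subspaces $L_1\subset L_2\subset\cdots$ with $\dim L_i\leq l_i$ such that $w_j^d=y_j^d$ in $S^d(W/L_i)$ outside a set of $M_i$ indices.

Put $\lambda_0=n^{1-1/(2d)}$. Proposition \ref{onestep} with $\lambda=\lambda_0$ gives $L_1$, with $l_1=2\lambda_0\log^2n$ and $M_1\leq N/2$. Suppose that $L_i$ has been constructed and that $M_i>n/\log n$. Cancelling the matched terms, we get an identity in $S^d(W/L_i)$ with $M_i$ terms on each side. The remaining $w_j$ form a generic family. So by Remark \ref{defect} their classes modulo $L_i$ have defect at most $nl_i$ over $k$. Apply Proposition \ref{onestep} in $W/L_i$ with $\lambda=\lambda_0+nl_i/M_i$. We obtain $L_{i+1}$, with
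\[
M_{i+1}\leq M_i/2,\qquad l_{i+1}=l_i\Bigl(1+\frac{2n\log^2n}{M_i}\Bigr)+l_1.
\]

There are $O(\log n)$ rounds. Since $M_{i-r}>2^rn/\log n$ for $0\leq r<i$, we have
\[
l_{i+1}\leq(i+1)\,l_1\prod_{r\geq0}\bigl(1+2^{1-r}\log^3n\bigr)
\leq\lambda_0\exp\bigl(O((\log\log n)^2)\bigr)=\lambda_0n^{o(1)}.
\]
This bound shows, inductively, that in every round $\dim W/L_i=n-o(n)$ and $\lambda\leq\lambda_0n^{o(1)}$, so that the hypotheses of the proposition do hold.

We stop when $M_i\leq n/\log n$. Let $L$ be spanned by $L_i$ and the $2M_i$ unmatched vectors. Then $w_j^d=y_j^d$ in $S^d(W/L)$ for all $j$, and the theorem follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Strassen's conjecture with an arbitrary summand}\label{arbitrary}

Fix a nonzero concise form $F\in S^dV$ over $k$ and let $m=\dim V$. We extend scalars to $\Omega$, and we put
\[
N=2\lfloor n^{d-3/2}/2\rfloor,\qquad\mathcal M=S^d(V\oplus W)/S^dW,
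\]
\[
c=\dim\mathcal M=(m+o(1))\frac{n^{d-1}}{(d-1)!}.
\]
The form $G$ will come from a family of $N$ linear forms which is as generic as possible, subject to the sum of their $d$-th powers being $F$ modulo $S^dW$.

\begin{lem}\label{construction}
For $n$ large there are $v_j\in V$ and $w_j\in W$, for $1\leq j\leq N$, such that
\begin{equation}\label{FG}
\sum_{j=1}^N(v_j+w_j)^d=F+G,\qquad\text{where }G=\sum_{j=1}^Nw_j^d,
\end{equation}
the family $(v_j+w_j)$ in $V\oplus W$ has defect $c$ over $k$, and each of its subfamilies of at most $N/2$ vectors is generic.
\end{lem}

\begin{proof}
Let $\Sigma_r:(V\oplus W)^r\to\mathcal M$ send a family to the class of the sum of its $d$-th powers. Consider the vectors $z+sx$, where $s=0,\ldots,d-1$, the vector $x$ runs over a basis of $V$, and $z^{d-2}$ runs over a basis of $S^{d-2}(V\oplus W)$. There are $r_0=O(n^{d-2})$ of them, and the span of their $(d-1)$-th powers contains all the $xz^{d-2}$. Since $V\cdot S^{d-1}(V\oplus W)$ maps onto $\mathcal M$, the differential of $\Sigma_{r_0}$ is surjective at this family. So for $r\geq r_0$ the differential of $\Sigma_r$ is surjective at every generic family. For $n$ large we have $r_0\leq N/4$.

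Take a generic family of $N/2$ vectors. Its image $h\in\mathcal M$ has algebraically independent coordinates over $k$. So some $k$-automorphism of $\Omega$ takes $h$ to $F-h$, and it carries our family to a generic family with image $F-h$. The two families together form a point $p$ of the fibre $\Sigma_N^{-1}(F)$.

Let $J$ be a set of at most $N/2$ indices. Its complement contains $r_0$ indices from one of the two halves. So the differential of $\Sigma_N$ at $p$ is already surjective in the directions outside $J$. It follows that the fibre is smooth of codimension $c$ at $p$, and that its component through $p$ dominates $(V\oplus W)^J$. This component is defined over $k$, and we take $(v_j+w_j)$ to be a generic point of it over $k$. The formula for $G$ follows by setting the variables of $V$ equal to zero.
\end{proof}

We keep these vectors for the rest of the section. Note that any $m$ of the $v_j$ form a basis of $V$, and any $n$ of the $w_j$ form a basis of $W$. The component of \eqref{FG} in $V\otimes S^{d-1}W$ reads
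\begin{equation}\label{forced}
\sum v_j\otimes w_j^{d-1}=0.
\end{equation}
We now show that these are essentially the only relations among the $w_j^{d-1}$, even modulo a small subspace.

\begin{lem}\label{relations}
Let $L\subset W$ have dimension $l=O(n/\log n)$, denote classes modulo $L$ by a bar, and let
\[
\mathcal R=\Bigl\{\alpha\in\Omega^N:\sum\alpha_j\bar w_j^{d-1}=0\Bigr\}.
\]
There is a set $J_0$ of $O(l)$ indices with the following property: for each $\alpha\in\mathcal R$ there is $\xi\in V^*$ such that $\alpha_j=\xi(v_j)$ for all $j\notin J_0$.
\end{lem}

\begin{proof}
{\em Claim 1: if $\alpha\in\mathcal R$, there is $\xi\in V^*$ such that $\alpha_j=\xi(v_j)$ for all but $o(N)$ indices.}

Let $K$ be generated by the coordinates of the vectors $a_j=(v_j,\alpha_j)\in\Omega^{m+1}$ and the entries of the map $W\to W/L$. The defect of $w$ over $k(v_1,\ldots,v_N)$ is at most $c$. Since $d\geq3$, we get
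\[
\df_K(\bar w)\leq c+N+ln=(m+o(1))\frac{n^{d-1}}{(d-1)!}.
\]
By \eqref{forced} we have $\sum a_j\otimes\bar w_j^{d-1}=0$, so Lemma \ref{spans}(i) gives
\[
\dim\langle a_j\otimes\bar w_j^{d-2}\rangle\leq(m+o(1))\frac{n^{d-2}}{(d-2)!}.
\]
Apply Lemma \ref{spans}(ii) in $W/L$, with $b=d-2$ and $t=n-l-n/\log n$. After removing $O(n^{d-2}\log n)=o(N)$ indices, the $a_j$ span a space of dimension at most $m+o(1)$, hence at most $m$. This space projects onto $V$, so it is the graph of a linear form $\xi$.

{\em Claim 2: if $\alpha\in\mathcal R$ has $M\leq N/2$ nonzero entries, then $M=O(l)$.}

The $w_j$ with $\alpha_j\neq0$ form a generic family. Over the field generated by $\alpha$ and the map $W\to W/L$, their classes have defect at most $M+ln$. By Lemma \ref{spans}(i),
\[
h:=\dim\langle\bar w_j^{d-2}:\alpha_j\neq0\rangle=O(M/n+l)=o(n^{d-2}).
\]
Lemma \ref{spans}(iii) with $t=n/2$ then gives $M\leq h+O(M/n+l)$. Hence $M=O(l)$.

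By Claim 2, the elements of $\mathcal R$ with at most $N/4$ nonzero entries form a subspace $\mathcal R_0$. Let $J_0$ be the support of a general element of $\mathcal R_0$. It contains the support of every element of $\mathcal R_0$, and $|J_0|=O(l)$. If $\alpha$ and $\xi$ are as in Claim 1, then $(\alpha_j-\xi(v_j))_j$ lies in $\mathcal R_0$ by \eqref{forced}, and the conclusion follows.
\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $F$ be a nonzero form of degree $d\geq3$ over $k$, written in its essential variables. Every form $G$ of degree $d$ in new variables satisfies
\[
\rk(F+G)\geq\rk(G)+\mu(F),
\]
and for every sufficiently large $n$ there is such a form in $n$ variables for which equality holds.
\end{thm}

\begin{proof}
The inequality is Proposition \ref{mulower}. By Remark \ref{transfer} it is enough to attain equality over $\Omega$. Let $G$ be as in Lemma \ref{construction} and put $\Delta=N-\rk(G)$. Write $G=\sum_{j=1}^Ny_j^d$, where exactly $\Delta$ of the $y_j\in W$ are zero.

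Since $\df_k(w)\leq c=O(\sqrt n\,N)$, Theorem \ref{stability} applies. So we may assume that $y_j-w_j\in L$ for all $j$, where $\dim L=O(n/\log n)$. Let $\eta\in W^*$ act on the two decompositions of $G$, and reduce modulo $L$. We find
\[
\sum\eta(y_j-w_j)\,\bar w_j^{d-1}=0.
\]
Apply Lemma \ref{relations} to these relations, with $\eta$ running over a basis of $W^*$. We obtain a set $J_0$ of $o(n)$ indices and a linear map $\pi:V\to W$ such that
\[
y_j=w_j+\pi v_j\qquad\text{for all }j\notin J_0.
\]
If $y_j=0$ then $w_j\in L$, and this happens for at most $\dim L$ indices. We add these indices to $J_0$. We still have $q:=|J_0|\leq n$, so the $w_j$ with $j\in J_0$ are linearly independent.

Applying the substitution $v+w\mapsto\pi v+w$ to \eqref{FG} gives $\sum(w_j+\pi v_j)^d=\pi F+G$. Subtracting $G=\sum y_j^d$ we get
\[
\pi F=\sum_{j\in J_0}(w_j+\pi v_j)^d-\sum_{j\in J_0,\ y_j\neq0}y_j^d.
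\]
There are $2q-\Delta$ linear forms on the right. Modulo $\pi(V)$ they span a space of dimension at least $q-\dim\pi(V)$. By Lemma \ref{twoforone},
\[
\rk(\pi F)\leq2\dim\pi(V)-\Delta,
\]
and so $\Delta\leq\mu(F)$. Therefore
\begin{equation}\label{exact}
N\geq\rk(F+G)\geq\rk(G)+\mu(F)\geq N,
\end{equation}
and equality holds throughout.
\end{proof}

\begin{cor}\label{universal}
A nonzero concise form $F\in S^dV$, with $d\geq3$, satisfies $\rk(F+G)=\rk(F)+\rk(G)$ for every form $G$ of degree $d$ in new variables if and only if
\[
\rk(F)+\rk(\pi F)=2\dim\pi(V)
\]
for some linear map $\pi$ defined on $V$.
\end{cor}

\begin{proof}
By Theorem \ref{main} we have $\mu(F)\leq\rk(F)$, and each of the two conditions says that equality holds.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Some examples}\label{examples}

\begin{lem}\label{linfactor}
If $F$ has $m\geq2$ essential variables and is divisible by a linear form, then $\mu(F)=2m-2$.
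\end{lem}

\begin{proof}
Setting the linear factor equal to zero gives $\mu(F)\geq2m-2$, and no proper quotient of $V$ can give more. The identity gives $2m-\rk(F)\leq m\leq2m-2$.
\end{proof}

\begin{prop}\label{classes}
Let $d\geq3$.

(i) A binary form of degree $d$ satisfies Strassen's Conjecture with every partner if and only if its rank is at most two.

(ii) A monomial of degree $d$ satisfies Strassen's Conjecture with every partner if and only if it is of the type $x^d$ or $xyz$.

(iii) For $s\geq2$, the cubics $x_0(x_1^2+\cdots+x_s^2)$ and $x_0(x_0^2+x_1^2+\cdots+x_s^2)$ satisfy Strassen's Conjecture with every partner.
\end{prop}

\begin{proof}
We have $\mu(x^d)=1=\rk(x^d)$. In all the other cases Lemma \ref{linfactor} applies.

(i) A form with two essential variables has $\mu(F)=2$.

(ii) If $1\leq a_1\leq\cdots\leq a_m$ and $m\geq2$, then by \cite{CCG}
\[
\rk(x_1^{a_1}\cdots x_m^{a_m})=\prod_{i\geq2}(a_i+1)\geq2^{m-1}\geq2m-2.
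\]
Equality holds throughout exactly when all $a_i=1$ and $m\leq3$.

(iii) These cubics have $s+1$ essential variables, and they have rank $2s$ by \cite[Proposition 7.2]{LT}.
\end{proof}

\begin{rem}
The monomial $x^{d-1}y$ is $1$-computable of rank $d$, see \cite[Proposition 4.2]{CCCGW}. Nevertheless, for every $d\geq3$ there is a form $G$ with
\[
\rk(x^{d-1}y+G)=\rk(G)+2.
\]
So not even one summand can be exempted from the hypothesis of Theorem \ref{mixed}.
\end{rem}

\begin{ex}
The ternary form $F$ of degree $11$ with $F^\perp=((X^2+Y^2+Z^2)^2,Y^5,Z^5)$ has rank $25$ and is $2$-computable but not $1$-computable, see \cite[Section 4]{CCCGW}. The monomial $x_0x_1^5x_2^5$ is $1$-computable of rank $36$. Theorem \ref{mixed} gives $\rk(F+x_0x_1^5x_2^5)=61$. Sums of this kind were left open in \cite[Section 6]{CCCGW}.
\end{ex}

\begin{rem}
By \eqref{exact}, the decomposition \eqref{FG} is minimal, although each of its terms involves both sets of variables. Taking $F=x^d$, we see that minimal decompositions of $x^d+G$ need not split, even though the rank is additive. Thus \cite[Question 2]{Te} and \cite[Conjecture 2]{CCO} have a negative answer in every degree $d\geq3$, already when one summand has rank one.
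\end{rem}

We end with Comon's Conjecture. The {\it tensor rank} of $G\in S^dW\subset W^{\otimes d}$ is the least number of decomposable tensors, not necessarily symmetric, whose sum is $G$.

\begin{prop}\label{comon}
For all $d\geq3$ and $m\geq1$ there is a form of degree $d$ over $k$ whose Waring rank exceeds its tensor rank by at least $(d-2)m$.
\end{prop}

\begin{proof}
By Remark \ref{transfer} we may work over $\Omega$. Let $F$ be the sum of the $d$-th powers of a basis of $V$, where $\dim V=m$. Then $\mu(F)=m$. The form $G$ of Lemma \ref{construction} has $\rk(G)=N-m$, by \eqref{exact}.

We bound the tensor rank by the usual substitution method, compare \cite{Li1}. Choose disjoint sets $J_1,\ldots,J_{d-1}$ of $m$ indices each. For $i<d$, the $v_j$ with $j\in J_i$ form a basis of $V$. So there is a projection $p_i$ of $V\oplus W$ onto $W$ which kills $v_j+w_j$ for all $j\in J_i$. Let $p_d$ be the projection onto $W$ with kernel $V$. The map $p_1\otimes\cdots\otimes p_d$ sends $F+G$ to $G$, and it kills at least $(d-1)m$ of the terms of \eqref{FG}. Hence the tensor rank of $G$ is at most $N-(d-1)m$.
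\end{proof}

%%%%%%%%%%%%%%%%%%%%
\end{document}
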